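\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\iddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\divisor}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
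\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\Large\textsc{$L^2$ extension on covering spaces and\\ very ampleness of adjoint line bundles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that $2K_X+(2n+2)L$ is very ample for every ample line bundle $L$ on a smooth projective $n$-fold $X$ with large fundamental group. There are corresponding statements for jets of any order and for quasi-projective quotients of bounded domains. The sections come from $L^2$ extension on a covering space, starting from the infinite fiber over a zero-dimensional log-canonical center.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we use $L^2$ extension to prove an effective embedding theorem (Theorem~\ref{main}) whose bound is linear in the dimension. Let $X$ be a smooth complex projective variety of dimension $n$ and $L$ an ample line bundle on $X$. Fujita \cite{F87} conjectured the following:
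\\

(*) \textit{$K_X+(n+1)L$ is globally generated and $K_X+(n+2)L$ is very ample.}
\\

The standard way to produce adjoint sections is to extend them from a log-canonical center; see Kim \cite{Ki} for a general $L^2$ theorem of this kind. For the first half of (*), this approach gave the quadratic bound of Angehrn and Siu \cite{AS}, the linear bound of Han \cite{Ha}, and recently the full statement \cite{OAI}.

Much less is known about the second half. Demailly \cite{D93} and Siu \cite{S96} showed that $2K_X+mL$ is very ample for $m$ depending only on $n$; by \cite{D96} one can take $m\ge 2+\binom{3n+1}{n}$. Combining \cite{OAI} with Castelnuovo--Mumford regularity \cite[Section 1.8]{L} gives a quadratic bound, at the price of replacing $2K_X$ by $(n+2)K_X$. When $L=K_X$ this bound is still quadratic, while (*) predicts a linear one.

\begin{question}\label{mainq}
Is $2K_X+mL$ very ample for some $m$ which is linear in $n$ and independent of $(X,L)$?
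\end{question}

The obstacle is that a log-canonical center is reduced. Extension from a point $x$ prescribes the value of a section but none of its derivatives. If we make the metric more singular at $x$, it may become non-integrable along a subvariety through $x$ whose singularities we cannot control.

We get around this when $X$ has \textbf{large fundamental group} in the sense of Koll\'ar \cite{Ko}, that is, when its universal cover $\pi:Y\to X$ contains no compact analytic subset of positive dimension. This class contains all aspherical projective manifolds, all those with a Stein covering space, and all those with a finite map to an abelian variety. On $Y$, a pole of arbitrarily high order at \textit{one} point $p\in\pi^{-1}(x)$ costs an arbitrarily small multiple of $L$. So we can find an $L^2$ adjoint section which has a prescribed jet at $p$ and vanishes on the rest of the fiber. A product of two such sections vanishes to order two on the rest of the fiber. When we sum this product over the sheets of $\pi$, only the sheet through $p$ contributes to the $1$-jet at $x$.
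\\

\noindent\textbf{Main Theorem} (contained in \textbf{Theorem~\ref{main}}) \textit{Let $X$ be a smooth projective variety of dimension $n$ with large fundamental group. Let $L$ be an ample and $P$ a nef line bundle on $X$. Then
$$2K_X+(2n+2)L+P$$
is very ample. More generally, $(k+1)(K_X+(n+1)L)+P$ is $k$-jet ample for every $k\ge1$.}
\\

In particular, if $K_X$ is also ample, then $(2n+4)K_X$ is very ample. This is within a factor of two of (*). The same proof applies to quasi-projective quotients of bounded domains, where it gives weights, independent of the lattice, in which automorphic forms separate points and tangent vectors (Section~\ref{appl}).

The proof has three parts. In Section~\ref{center} we find a $\QQ$-divisor $D\sim_\QQ tL$ with $t<n+1$ whose non-klt locus has $x$ as an isolated point. In Steps 1--4 of Section~\ref{proof} we extend sections from $\pi^{-1}(x)$ to $Y$. In Steps 5 and 6 we multiply them and descend to $X$.

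\begin{remark}\textit{What is not proved.}

We do not prove the second half of (*). The second copy of $K_X$ is inherent in taking a product, and Question~\ref{mainq} is answered only under a hypothesis on a covering space. With the constant $2n+2$ some hypothesis is necessary, as projective space shows. We do not claim that this constant is optimal within the class considered.
\end{remark}

\begin{remark}\textit{Comparison with earlier work on covering spaces.}

Hwang and To \cite{HT} obtain very ampleness on ball quotients of large injectivity radius. When the algebraic fundamental group is large, G.~and L.~F.~Di Cerbo \cite{DD} show that Seshadri constants become arbitrarily large on finite \'etale covers; Lemma~\ref{pole} is an analogue for an infinite cover. These results embed a cover of $X$ of uncontrolled degree, whereas we embed $X$ itself.

Summing products of $L^2$ sections over a cover goes back to Poincar\'e. Following Gromov \cite{G}, it was used for non-vanishing theorems by Koll\'ar \cite{Ko} and Takayama \cite{T99}. For abelian covers it corresponds to the continuous global generation of Pareschi and Popa \cite{PP}. What we add is the simultaneous use of a periodic singularity along the whole fiber and a non-periodic one at a single point.
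\end{remark}

\begin{remark}\textit{The input from Fujita's freeness conjecture.}

Theorem~\ref{point} is a variant of the construction in \cite{OAI}. The idea of minimizing an exponential sum of vanishing orders, the compactness argument with flags and the use of the Brunn--Minkowski inequality are all taken from there. Global generation alone is not enough for us: we need the divisor, at every smooth point of a possibly singular variety. We therefore give a complete proof, shortened by summing over all degrees at once.
\end{remark}

\noindent\textbf{Notation and Conventions}

\begin{enumerate}
\item Varieties are irreducible, defined over $\CC$, and $n\ge1$. Line bundles are written additively.
\item A line bundle $B$ on a complex manifold $X$ is \textit{$k$-jet ample} if $H^0(X,B)\to\bigoplus_i B\otimes\OO_X/\mm_{x_i}^{k_i}$ is surjective for all distinct points $x_1,\dots,x_r$ and positive integers $k_i$ with $\sum k_i=k+1$. For projective $X$, $1$-jet ample means very ample.
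\item Multiplier ideals $\JJ$ and log-canonical thresholds are taken only on smooth loci.
\end{enumerate}

\section{Preliminaries}

\subsection{Valuations and thresholds}

Let $V$ be a normal projective variety. By a \textit{valuation} we mean a quasi-monomial one \cite{JM} whose center meets $V_{\reg}$. It is given by a log-resolution $V'\to V$, a stratum $E\subset E_1\cap\dots\cap E_r$ of an snc divisor containing the exceptional locus, and weights $u_1,\dots,u_r>0$. Its center $c(v)$ is the image of $E$, a closed subvariety of $V$. Its log discrepancy is $A(v)=\sum u_iA(E_i)$. We allow the trivial valuation $v=0$, for which $r=0$, $c(v)=V$ and $A(v)=0$.

We use the following facts at a point $z\in V_{\reg}$. For the first three, see \cite[Chapter 9]{L}, \cite{JM} and \cite{DK}. The last is the summation formula \cite{Ta}, \cite{JMi}.

\begin{enumerate}
\item[(V1)] If $z\in c(v)$, then $v(s)\le A(v)\mult_z(s)$ for each nonzero germ $s$ at $z$.
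\item[(V2)] Let $V'$ be a log-resolution of finitely many effective divisors $D_i$. For any $v$ there is a valuation $v'$, monomial with respect to the snc divisor on $V'$, such that $v'(D_i)=v(D_i)$, $A(v')\le A(v)$ and $c(v')\supset c(v)$.
\item[(V3)] For a nonzero ideal $\fa$, we have $\lct_z(\fa)\le c$ if and only if $A(v)\le c\,v(\fa)$ for some $v\ne0$ with $z\in c(v)$. In an algebraic family of ideals, this condition is Zariski closed in $z$ and the parameter.
\item[(V4)] $\JJ((\fa_1+\dots+\fa_r)^c)=\sum\JJ(\fa_1^{c_1}\cdots\fa_r^{c_r})$, where the sum is over $c_i\ge0$ with $\sum c_i=c$.
\end{enumerate}

We also use a theorem of K.~Fujita \cite[Theorem 2.3]{F18}. Let $L$ be ample, let $n=\dim V\ge2$, and let $E_x$ be the exceptional divisor over a smooth point $x$. Then
\begin{equation}\label{vol}
\vol(L-sE_x)\ge (L^n)-s^n\qquad(s\ge0),
\end{equation}
and the Seshadri constant $\varepsilon(L,x)$ is the largest number $\varepsilon$ such that equality holds on all of $[0,\varepsilon]$.

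\subsection{Two counting lemmas}

For a finite set $S\subset\ZZ_{\ge0}^d$ put $h(S)=(d!\,\#S)^{1/d}$. For $\beta\in\ZZ_{\ge0}^d$ put $|\beta|=\sum\beta_i$.

\begin{lemma}\label{BM}
Let $S,S'\subset\ZZ_{\ge0}^d$ be finite and nonempty. Then $h(S+S'+\{0,1\}^d)\ge h(S)+h(S')$, and the mean of $|\beta|$ over $S$ is at least $\frac{d}{d+1}h(S)-\frac d2$.
\end{lemma}

\begin{proof}
The first claim is the Brunn--Minkowski inequality for $S+[0,1]^d$ and $S'+[0,1]^d$. For the second, among subsets of the positive orthant of volume $\#S$, the simplex $\{|\beta|\le h(S)\}$ has the least mean of $|\beta|$, namely $\frac d{d+1}h(S)$. Compare it with $S+[0,1]^d$.
\end{proof}

\begin{lemma}\label{hilb}
Let $L$ be a line bundle on $V$ with $eL$ very ample, and let $W\subset V$ be a subvariety of dimension $d\ge1$. For $l\ge e^d$, the image of $H^0(V,leL)\to H^0(W,leL)$ has dimension at least $e^d(l-e^d)^d/d!$.
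\end{lemma}

\begin{proof}
In the embedding by $eL$, the degree of $W$ is $e^d(L^d\cdot W)\ge e^d$. This is the rank of the homogeneous coordinate ring of $W$ over the polynomial ring in $d+1$ general linear forms. A further general linear form $\ell$ generates the extension of fraction fields. So $1,\ell,\dots,\ell^{e^d-1}$ are linearly independent over the polynomial ring, and the dimension is at least $\sum_{i<e^d}\binom{l-i+d}{d}$.
\end{proof}

\subsection{The $\db$ equation}

\begin{proposition}[{\cite[Th\'eor\`eme 5.1]{D82}}]\label{dbar}
Let $(Y,\omega)$ be a K\"ahler manifold of dimension $n$ which admits some complete K\"ahler metric. Let $(M,g)$ be a singular hermitian line bundle with curvature current at least $\delta\omega$, where $\delta>0$. For each $\db$-closed $M$-valued $(n,1)$ form $\eta$ of finite $L^2$ norm, there is an $M$-valued $(n,0)$ form $u$ with $\db u=\eta$ and $\|u\|_g^2\le\delta^{-1}\|\eta\|_g^2$.
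\end{proposition}

A smooth quasi-projective variety admits a complete K\"ahler metric \cite[Section 1]{D82}, and hence so does each of its covering spaces.

\section{A point as a log-canonical center}\label{center}

\begin{theorem}\label{point}
Let $V$ be a normal projective variety of dimension $n$, $L$ an ample line bundle and $x\in V_{\reg}$. There exist a rational number $t<n+1$ and an effective $\QQ$-divisor $D\sim_\QQ tL$ such that $x$ is an isolated point of the zero set of $\JJ(D)$.
\end{theorem}

Suppose first that $\varepsilon(L,x)\ge1$, which is always the case if $n=1$. Take a rational number $s$ with $\frac n{n+1}<s<1$. Then $\frac ns(L-sE_x)$ is ample. Take a general member of a large multiple of this class and divide by that multiple. Its image in $V$ has multiplicity $n$ at $x$ and is klt elsewhere on $V_{\reg}$, as required. So for the rest of this section we assume that $\varepsilon(L,x)<1$.

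\subsection{A minimization problem}

Put $R_m=H^0(V,mL)$ and $N_m=\dim R_m$. Fix $e$ with $eL$ very ample. Since $eL-E_x$ is nef, there is a constant $C_0$ with $\mult_x(s)\le C_0m$ for all $0\ne s\in R_m$.

We will choose real numbers $a>1$, $T>n+1$, $0<\sigma_0<\sigma_1$ and an integer $M$. For a valuation $v$ and $\sigma\in[\sigma_0,\sigma_1]$, define
\begin{equation}\label{Phi}
\Phi(v,\sigma)=\sigma^T\exp\Big(\frac{A(v)}{a\sigma}\Big)\cdot\min\sum_{m=0}^M\sum_{i=1}^{N_m}\exp\big(-\sigma m-v(s_{m,i})\big),
\end{equation}
where the minimum is over bases $(s_{m,i})_i$ of the spaces $R_m$. It is attained by any bases adapted to the filtrations defined by $v$. The double sum is at least $1$, because of the term $m=0$. We write $\av{\cdot}_{v}$ for the average over the indices $(m,i)$, weighted by the terms of the double sum.

\begin{lemma}\label{gain}
There are $\delta_0,\sigma^*>0$, depending only on $(V,L,x)$, with the following property. Let $\sigma_1\le\sigma^*$, and let $M$ be large in terms of $\sigma_0$. If $(v,\sigma)$ minimizes $\Phi$ among the pairs with $x\in c(v)$, then $A(v)\ge\delta_0\sigma$.
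\end{lemma}

\begin{proof}
Since $(L^n)\ge1$ and $\varepsilon(L,x)<1$, the theorem quoted at \eqref{vol} gives
$$S:=\frac1{(L^n)}\int_0^\infty\vol(L-sE_x)\,ds>\frac n{n+1}.$$
By Fatou's lemma, bases adapted to $\mult_x$ satisfy $\liminf_m\frac1{mN_m}\sum_i\mult_x(s_{m,i})\ge S$. Also $N_m\sim(L^n)m^n/n!$. Hence for $M=\infty$ and $\sigma\to0$ we have
$$\sigma\av m_0\to n+1,\qquad \sigma^2\av{m^2}_0\to(n+1)(n+2),\qquad\liminf\sigma\av{\mult_x}_0\ge(n+1)S>n.$$
So there are $c,C,\sigma^*>0$ such that $\sigma\av m_0\le C$, $\sigma^2\av{m^2}_0\le C$ and $\sigma\av{\mult_x}_0\ge n+c$ on $[\sigma_0,\sigma^*]$, once $M$ is large. Using $\exp(-y)\le1-y+y^2$ for $y\ge0$, we get
$$\frac{\Phi(\kappa\sigma\mult_x,\sigma)}{\Phi(0,\sigma)}\le \exp(n\kappa)\big(1-(n+c)\kappa+CC_0^2\kappa^2\big)=:1-c',$$
and $c'>0$ for a fixed small $\kappa>0$. On the other hand, (V1) gives
$$\frac{\Phi(v,\sigma)}{\Phi(0,\sigma)}\ge1-A(v)C_0\av m_0\ge1-CC_0\frac{A(v)}\sigma .$$
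Take $\delta_0=c'/(CC_0)$.
\end{proof}

We now fix the parameters, in this order.

\begin{enumerate}
\item[(P1)] Choose $a>1$ and $T>n+1$ with $aT<n+1+\delta_0$.
\item[(P2)] Choose an integer $l$ with $\theta:=\frac{l-e^n}{l+n}>\frac1a$, and put $J=e(l+n)$.
\item[(P3)] Choose $\rho>0$ and $\sigma_1\le\sigma^*$ such that $(\theta-\rho)\frac{\sigma J}{\exp(\sigma J)-1}-\frac\sigma2>\frac1a$ for $0<\sigma\le\sigma_1$.
\item[(P4)] Choose $\sigma_0<\sigma_1$ with $\sigma_0^T\sum_{m\ge0}\exp(-\sigma_0m)N_m<\sigma_1^T$. This is possible since $T>n+1$.
\item[(P5)] Choose $M>J$ as in Lemma~\ref{gain}, and so large that
$$\sum_{m>M-J}\exp(-\sigma_0m)N_m\big(n!N_m+(n+1)J\big)\le\rho.$$
\end{enumerate}

A \textit{list} is a family $\nu=(\nu_{m,i})$ of nonnegative real numbers, for $m\le M$ and $i\le N_m$, which is nonincreasing in $i$. Let $Z_\nu\subset V_{\reg}$ be the set of points $z$ for which there are bases and a valuation $v\ne0$ with $z\in c(v)$ and $v(s_{m,i})\ge\nu_{m,i}A(v)$ for all $(m,i)$.

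\begin{lemma}\label{compact}
If $\nu$ is rational, then $Z_\nu$ is Zariski closed in $V_{\reg}$. Moreover, $\Phi$ attains its infimum on the set of pairs $(v,\sigma)$ with $x\in c(v)$.
\end{lemma}

\begin{proof}
We may assume $\nu\ne0$ in the first claim. Let $\mathcal F$ be the product of the complete flag varieties of $R_0,\dots,R_M$. For a point of $\mathcal F$, let $\mathfrak b_{m,i}$ be the base ideal of its $i$-dimensional subspace of $R_m$. For a sufficiently divisible integer $q$, put
$$\fa_\nu=\sum_{\nu_{m,i}>0}\mathfrak b_{m,i}^{\,q/\nu_{m,i}}.$$
For bases adapted to these flags, the inequalities defining $Z_\nu$ are equivalent to $v(\fa_\nu)\ge qA(v)$. By (V3), the condition $\lct_z(\fa_\nu)\le1/q$ defines a closed subset $I_\nu\subset V_{\reg}\times\mathcal F$ whose projection is $Z_\nu$. Since $\mathcal F$ is projective, $Z_\nu$ is closed.

Now take a minimizing sequence. Its log discrepancies are bounded, since the double sum in \eqref{Phi} is at least $1$. After passing to a subsequence, the values of $\sigma$ converge and the log discrepancies tend to some $\lambda\ge0$. If infinitely many of the valuations are trivial, we are done. Otherwise their lists $v(s_{m,i})/A(v)$ are bounded by (V1), and we may assume that they converge to a list $\nu$. If $\nu=0$, the trivial valuation attains the infimum.

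If $\nu\ne0$, choose nonzero rational lists $\nu^{(j)}$ increasing to $\nu$, strictly smaller than $\nu$ in each positive entry. The fibers of the $I_{\nu^{(j)}}$ over $x$ are nonempty, closed and decreasing, so they have a common point. Fix bases adapted to these flags and a log-resolution of their divisors. By (V2), for each $j$ there is a monomial valuation $v_j$ on this resolution with $x\in c(v_j)$, $A(v_j)\le1$ and $v_j(s_{m,i})\ge\nu^{(j)}_{m,i}$. Such valuations lie in finitely many compact simplices. A limit point $v$ satisfies $x\in c(v)$, $A(v)\le1$ and $v(s_{m,i})\ge\nu_{m,i}$. Then $\lambda v$, with the limit value of $\sigma$, attains the infimum.
\end{proof}

\subsection{The center of a minimizer}

Fix a minimizing pair $(v,\sigma)$, let $\Phi_{\min}=\Phi(v,\sigma)$, and write $\av\cdot=\av\cdot_v$.

\begin{proposition}\label{centerpoint}
The center of $v$ is the point $x$.
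\end{proposition}

\begin{proof}
Suppose that $W=c(v)$ has dimension $d\ge1$. Let $E\subset V'$ be the stratum and $u=(u_1,\dots,u_r)$ the weights defining $v$. Take a general point $y\in E$, with image $z$. Then $V$ and $W$ are smooth at $z$, the map $E\to W$ is smooth at $y$, and only the components $E_1,\dots,E_r$ of the snc divisor pass through $y$. Choose local coordinates $(\xi,w,\zeta)$ at $y$, where $\xi_i$ defines $E_i$ and $w_1,\dots,w_d$ are pulled back from functions on $V$ restricting to coordinates on $W$ centered at $z$. For $\epsilon>0$, let $v_\epsilon$ be the monomial valuation with weights $u$ on $\xi$, $\epsilon$ on each $w_j$, and $0$ on $\zeta$. Then
$$c(v_\epsilon)=\{z\},\qquad A(v_\epsilon)=A(v)+d\epsilon.$$

Trivialize $L$ near $z$ and expand sections in the monomials $\xi^\alpha w^\beta\zeta^\gamma$. Order the exponents by $u\cdot\alpha$, then by $|\beta|$, then by $|\gamma|$, and then lexicographically. This is a well-ordering compatible with addition. Let $\Gamma_m$ be the set of smallest exponents of the nonzero elements of $R_m$. Then $\#\Gamma_m=N_m$ and $\Gamma_m+\Gamma_j\subset\Gamma_{m+j}$. A basis with distinct smallest exponents is adapted to $v$. On such a basis, $v=u\cdot\alpha$ and $v_\epsilon=u\cdot\alpha+\epsilon|\beta|$ for small $\epsilon$. Therefore
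\begin{equation}\label{var}
\log\frac{\Phi(v_\epsilon,\sigma)}{\Phi_{\min}}\le\epsilon\Big(\frac d{a\sigma}-\av{|\beta|}\Big)+O(\epsilon^2).
\end{equation}

We claim that the coefficient of $\epsilon$ is negative. A section of $jL$ which is nonzero on $W$ restricts on $E$ to a power series in $w$ alone, so its smallest exponent is of the form $(0,\beta,0)$. Let $B_j$ be the set of these $\beta$. Lemma~\ref{hilb} gives $h(B_{el})\ge e(l-e^n)=\theta J$. Since $eL$ is very ample, $B_e$ contains $0$ and the unit vectors, so $B_{en}\supset\{0,1\}^d$.

Put $h_m(\alpha,\gamma)=h(\{\beta:(\alpha,\beta,\gamma)\in\Gamma_m\})$. By Lemma~\ref{BM}, we have $h_{m+J}\ge h_m+\theta J$ wherever $h_m>0$. So for all $(\alpha,\gamma)$,
$$h_{m+J}^{d+1}\ge h_m^{d+1}+(d+1)\theta J\,h_m^d .$$
Multiply by $\exp(-\sigma m-u\cdot\alpha)/d!$ and sum over $\alpha$, $\gamma$ and $m\le M-J$. Note that $h_m^d/d!$ is the number of basis elements with given $(m,\alpha,\gamma)$. Regard $h$ as a function of the basis element, and divide by the double sum in \eqref{Phi}, which is at least $1$. Since $h_m\le n!N_m$, (P5) bounds the omitted terms with $m>M-J$, and we obtain
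$$\exp(\sigma J)\av h\ge\av h+(d+1)\theta J-\rho .$$
The second part of Lemma~\ref{BM} and (P3) now give
$$\sigma\av{|\beta|}\ge\frac{d\sigma}{d+1}\av h-\frac{d\sigma}2\ge d\Big((\theta-\rho)\frac{\sigma J}{\exp(\sigma J)-1}-\frac\sigma2\Big)>\frac da .$$
This proves the claim.

Call a rational list $\nu$ \textit{improving} if, for some $\lambda>0$,
$$\sigma^T\exp\Big(\frac\lambda{a\sigma}\Big)\sum_{m,i}\exp(-\sigma m-\lambda\nu_{m,i})<\Phi_{\min}.$$
By \eqref{var}, every point $z$ of a dense open subset of $W$ lies in $Z_\nu$ for some improving $\nu$. These are countably many closed sets and $\CC$ is uncountable, so one of them contains $W\cap V_{\reg}$. In particular it contains $x$. Rescaling the corresponding valuation to have log discrepancy $\lambda$ contradicts the definition of $\Phi_{\min}$.
\end{proof}

\subsection{Construction of the divisor}

\begin{proof}[Proof of Theorem~\ref{point}]
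Fix bases adapted to $v$ and form the effective real divisor
$$D_0=a\sigma\av{\divisor(s_{m,i})}\equiv t_0L,\qquad t_0=a\sigma\av m.$$
By (P4), $\Phi(0,\sigma_0)<\sigma_1^T\le\Phi(v,\sigma_1)$, so $\sigma<\sigma_1$. Hence the derivative of $\log\Phi$ in $\sigma$ is nonnegative:
$$\frac T\sigma-\frac{A(v)}{a\sigma^2}-\av m\ge0.$$
With Lemma~\ref{gain} and (P1), this gives $t_0\le aT-\delta_0<n+1$. Differentiating $\Phi(\lambda v,\sigma)$ at $\lambda=1$ gives $v(D_0)=A(v)$.

Next we show that $(V,D_0)$ is lc at $x$, using the summation formula as in \cite{XZ}. Write $j$ for $(m,i)$. Let $v'$ be a valuation with $x\in c(v')$, let $\epsilon>0$, and put
$$b_j=v(s_j)+\epsilon v'(s_j),\qquad\lambda=A(v)+\epsilon A(v').$$
Choose rational numbers $0\le\nu_j\le b_j/\lambda$, not all zero. Let $\fa$ be the ideal generated near $x$ by the $s_j^{q/\nu_j}$ with $\nu_j>0$, where $q$ is sufficiently divisible. Suppose that $\lct_x(\fa)>1/q$. By (V4), there are $c_j\ge0$ with $\sum c_j=1$ such that $\sum(c_j/\nu_j)\divisor(s_j)$ is klt at $x$. Evaluating $v$ and $\epsilon v'$ on this divisor and adding, we get $\sum c_jb_j/\nu_j<\lambda$, contrary to the choice of the $\nu_j$.

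So by (V3) there is a valuation $v''$ with $x\in c(v'')$, $A(v'')=\lambda$ and $v''(s_j)\ge\lambda\nu_j$. Letting $\nu_j\to b_j/\lambda$, we find
$$\Phi_{\min}\le\sigma^T\exp\Big(\frac{A(v)+\epsilon A(v')}{a\sigma}\Big)\sum_j\exp\big(-\sigma m-v(s_j)-\epsilon v'(s_j)\big).$$
Equality holds at $\epsilon=0$, and the derivative there gives $v'(D_0)\le A(v')$. Thus $(V,D_0)$ is lc at $x$.

Let $G$ be a general member of $|eL|$ through $x$, and choose a rational number $0<\eta<1$ with $t_0+e\eta<n+1$. By Proposition~\ref{centerpoint}, $v(G)\ge v(\mm_x)>0$. Decrease the coefficients of the $\divisor(s_j)$ in $D_0$ slightly, to rational numbers. The resulting divisor $D_1$ is klt near $x$, and we may assume $v(D_1)>A(v)-\eta v(\mm_x)$. Then $D=D_1+\eta G$ is not klt at $x$. Away from $x$ we have $\JJ(D)=\JJ(D_1)$ for general $G$, by the Bertini theorem for multiplier ideals \cite[(9.2.29)]{L}. So $D$ has the required properties.
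\end{proof}

\section{$L^2$ extension on a covering space}

\subsection{Statement of the main theorem}

\begin{theorem}\label{main}
Let $V$ be a normal projective variety of dimension $n$, with an ample line bundle $L$ and a nef line bundle $P$. Let $X\subset V_{\reg}$ be a nonempty Zariski open subset and $\pi:Y\to X$ a connected unramified covering. Assume one of the following:
\begin{itemize}
\item[(A)] $X=V$, the covering is Galois, and $Y$ contains no compact analytic subset of positive dimension;
\item[(B)] $Y$ admits a bounded holomorphic map to some $\CC^N$ with discrete fibers.
\end{itemize}
Then for every $k\ge1$, the line bundle
$$(k+1)\big(K_X+(n+1)L\big)+P$$
is $k$-jet ample on $X$. The required jets are realized by algebraic sections.
\end{theorem}

Case (A), for the universal cover, is the Main Theorem of the introduction.

\subsection{Proof of the main theorem}\label{proof}

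\noindent\textit{\textbf{Step 0}. Metrics and Hilbert spaces}
\\

\noindent Give $L$ a root $h_L$ of a Fubini--Study metric on $V$. Its curvature $\omega$ is a K\"ahler form on $X$. For each rational $\delta>0$, the class $P+\delta L$ is ample. So $P$ has a metric $h_P$, continuous on $V$ and smooth on $X$, with curvature at least $-\delta\omega$. We omit $\pi^*$ from the notation for metrics and forms.

Let $\HH(P)$ be the space of holomorphic sections $F$ of $\pi^*(K_X+(n+1)L+P)$ whose adjoint norm
$$\|F\|^2=\int_Y|F|^2\cdot h_L^{n+1}h_P$$
is finite. Since $V$ is compact, this space does not depend on the choice of $h_P$.

Let $U'\Subset U\Subset X$ be coordinate balls on which the line bundles are trivialized. Let $F^{(j)}$ be the functions on $U$ given by $F$ on the sheets of $\pi^{-1}(U)$. The sub-mean-value inequality gives
\begin{equation}\label{mean}
\sum_j\sup_{U'}|F^{(j)}|^2\le C\|F\|^2.
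\end{equation}

For each $x\in X$, fix $D_x\sim_\QQ t_xL$ as in Theorem~\ref{point}, and let $\Sigma_x\subset X$ be the zero set of $\JJ(D_x)$. Let $\varphi_x$ be the logarithm of the squared $h_L^{t_x}$-length of the multi-valued section defining $D_x$, pulled back to $Y$. Then $\varphi_x$ is bounded above and $\iddb\varphi_x\ge-t_x\omega$. The function $\exp(-\varphi_x)$ fails to be locally integrable exactly on $\pi^{-1}(\Sigma_x)$.

Put $\delta_x=(n+1-t_x)/3$ and choose $h_P$ for this value of $\delta$. If $\psi$ is a quasi-psh function on $Y$ with $\iddb\psi\ge-\delta_x\omega$, then the metric
\begin{equation}\label{metric}
g=h_L^{n+1}h_P\exp(-\varphi_x-\psi)
\end{equation}
has curvature at least $\delta_x\omega$, and Proposition~\ref{dbar} applies. If $\psi$ is bounded above, then finiteness of the $g$-norm implies finiteness of $\|\cdot\|$.
\\

\noindent\textit{\textbf{Step 1}. Extension from a fiber}

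\begin{proposition}\label{fiber}
Let $x\in X$. Any square-summable family of values on $\pi^{-1}(x)$ is the restriction of a section $F\in\HH(P)$ which vanishes on $\pi^{-1}(\Sigma_x\setminus\{x\})$.
\end{proposition}

\begin{proof}
Take a coordinate ball $U$ about $x$ with $\overline U\cap\Sigma_x=\{x\}$, and a cut-off function $\chi$, compactly supported in $U$ and equal to $1$ near $x$. Let $c_j$ be the prescribed value on the $j$-th sheet, in a fixed trivialization over $U$. Let $F_0$ be the smooth section equal to $c_j\chi$ on the $j$-th sheet and to zero outside $\pi^{-1}(U)$.

Use \eqref{metric} with $\psi=0$. The support of $\db\chi$ avoids $\Sigma_x$, and the metric is the same on every sheet. Hence $\|\db F_0\|_g^2\le C\sum|c_j|^2<\infty$. Solve $\db u=\db F_0$ with $\|u\|_g<\infty$. Near each point of $\pi^{-1}(\Sigma_x)$, the form $u$ is holomorphic and $|u|^2\exp(-\varphi_x)$ is integrable, so $u$ vanishes at that point. Take $F=F_0-u$.
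\end{proof}

\noindent\textit{\textbf{Step 2}. A pole of high order at one point}
\\

\noindent This is the only step in which (A) or (B) is used.

\begin{lemma}\label{pole}
Let $p\in Y$, $\delta>0$ and $b>0$, and let $z$ be coordinates centered at $p$. There is a quasi-psh function $\psi$ on $Y$, bounded above, with $\iddb\psi\ge-\delta\omega$, which is locally bounded on a punctured neighborhood of $p$ and satisfies $\psi\le b\log|z|^2+O(1)$ near $p$.
\end{lemma}

\begin{proof}
In case (B), let $f$ be the given map and take $\psi=b\log|f-f(p)|^2$.

In case (A), choose $l$ such that $P'=lL-K_X-(n+1)L$ is nef. Then $\HH=\HH(P')$ is a Hilbert space of sections of $\pi^*(lL)$, on which the covering group acts unitarily. Let $\kappa=\sum|\tau_j|^2_{h_L^l}$ be its Bergman function, where $(\tau_j)$ is an orthonormal basis. It is continuous and invariant under the covering group, and it is positive by Proposition~\ref{fiber}. As $X$ is compact, $\kappa$ lies between two positive constants.

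Let $\HH_0\subset\HH$ be the subspace of sections vanishing to order at least $q$ at $p$, where $q\ge bl/\delta$. It is closed and has finite codimension. Write $\kappa=\kappa_0+\kappa_1$ for the Bergman functions of $\HH_0$ and $\HH_0^\perp$. Applying \eqref{mean} to finitely many balls covering $X$, we see that the length of each element of $\HH$ tends to zero at infinity in $Y$. Since $\HH_0^\perp$ has finite dimension, $\kappa_1$ tends to zero at infinity as well. So the analytic set $\{\kappa_0=0\}$ is compact, and by (A) it is finite.

Put $\psi=\frac\delta l\log\kappa_0$. It is bounded above, it is locally bounded off a finite set, and $\iddb\psi\ge-\delta\omega$. The Schwarz lemma, applied to the unit ball of $\HH_0$, gives $\kappa_0\le C|z|^{2q}$ near $p$.
\end{proof}

\noindent\textit{\textbf{Step 3}. Extension of a jet}

\begin{proposition}\label{jet}
Let $x\in X$ and $p\in Y$, and suppose that either $\pi(p)=x$ or $\pi(p)\notin\Sigma_x$. Then any jet at $p$, of any order, is the jet of a section $F\in\HH(P)$ which vanishes on $\pi^{-1}(x)\setminus\{p\}$.
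\end{proposition}

\begin{proof}
Let $j$ be the order of the jet. Take $\psi$ from Lemma~\ref{pole} with $\delta=\delta_x$ and $b=n+j$, and use the metric \eqref{metric}. Choose a small ball about $p$ whose closure contains no point of $\pi^{-1}(\Sigma_x)$ other than $p$, and on which $\psi$ is locally bounded away from $p$. Represent the jet by a holomorphic section on this ball, and multiply it by a cut-off function equal to $1$ near $p$. Call the result $F_0$.

On the support of $\db F_0$, the function $\psi$ is bounded and $\exp(-\varphi_x)$ is integrable. So we can solve $\db u=\db F_0$ with $\|u\|_g<\infty$. Near $p$, the form $u$ is holomorphic and $|u|^2|z|^{-2(n+j)}$ is integrable, so $u$ vanishes to order at least $j+1$. Since $\psi$ is bounded above, $u$ also vanishes on $\pi^{-1}(x)$, as in Step 1. Take $F=F_0-u$.
\end{proof}

\noindent\textit{\textbf{Step 4}. Separating a point from another fiber}
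\\

\noindent We have no control of $\Sigma_x$ away from $x$. The next lemma shows that none is needed.

\begin{lemma}\label{separate}
If $\pi(p)\ne x$, there is a section $G\in\HH(0)$ which vanishes on $\pi^{-1}(x)$ and is nonzero at $p$.
\end{lemma}

\begin{proof}
If $\pi(p)\notin\Sigma_x$, apply Proposition~\ref{jet}. Suppose that $\pi(p)\in\Sigma_x$. Proposition~\ref{fiber}, applied at the point $\pi(p)$, gives $G_1\in\HH(0)$ with $G_1(p)\ne0$. By \eqref{mean}, its values on $\pi^{-1}(x)$ are square-summable. Proposition~\ref{fiber}, applied at $x$, gives $G_2\in\HH(0)$ with the same values on $\pi^{-1}(x)$ and with $G_2(p)=0$. Take $G=G_1-G_2$.
\end{proof}

\noindent\textit{\textbf{Step 5}. From $Y$ to $X$}
\\

\noindent Let $k\ge1$, $F_0\in\HH(P)$ and $F_1,\dots,F_k\in\HH(0)$. With the notation of \eqref{mean}, define
$$s=\Tr(F_0\cdots F_k)=\sum_jF_0^{(j)}F_1^{(j)}\cdots F_k^{(j)}.$$
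There are at least two factors, so the series converges absolutely and locally uniformly by \eqref{mean} and the Cauchy--Schwarz inequality. It defines a holomorphic section of $(k+1)(K_X+(n+1)L)+P$ on $X$, and its jets can be computed term by term.

This section is algebraic also when $X\ne V$. Indeed, since $2/(k+1)\le1$, H\"older's inequality gives
$$\int_X|s|^{2/(k+1)}\le\int_Y|F_0\cdots F_k|^{2/(k+1)}\le\prod_{i=0}^k\|F_i\|^{2/(k+1)}<\infty,$$
where the metrics $h_L$ and $h_P$ are understood. Take a smooth projective compactification of $X$ which maps to $V$ and has snc boundary. A holomorphic function $f$ off an snc divisor, with $|f|^{2/(k+1)}$ locally integrable, has poles of order at most $k$ along the divisor. So $s$ is meromorphic on the compactification, hence algebraic.
\\

\noindent\textit{\textbf{Step 6}. Separation of jets}
\\

\noindent Let $x_1,\dots,x_r\in X$ be distinct and let $k_1+\dots+k_r=k+1$ with $k_i\ge1$. By symmetry and linearity, it suffices to find a section which has a prescribed class modulo $\mm_{x_1}^{k_1}$ and vanishes to order at least $k_i$ at $x_i$ for each $i\ge2$.

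Fix $p\in\pi^{-1}(x_1)$. By Proposition~\ref{jet} and Lemma~\ref{separate}, there are sections $G_1,\dots,G_r\in\HH(0)$, all nonzero at $p$, such that $G_i$ vanishes on $\pi^{-1}(x_i)\setminus\{p\}$. For any $F\in\HH(P)$ vanishing on $\pi^{-1}(x_1)\setminus\{p\}$, consider
$$s=\Tr\big(F\cdot G_1^{k_1-1}G_2^{k_2}\cdots G_r^{k_r}\big).$$
The product has exactly $k+1$ factors. For $i\ge2$, every term of the series vanishes to order at least $k_i$ at $x_i$. At $x_1$, every term other than the one from the sheet through $p$ vanishes to order at least $1+(k_1-1)=k_1$.

Therefore, modulo $\mm_{x_1}^{k_1}$, the section $s$ equals the germ of $F$ at $p$ multiplied by a fixed nonvanishing germ. By Proposition~\ref{jet}, the jet of $F$ at $p$ can be prescribed freely. Theorem~\ref{main} follows. \qed

\section{Pluricanonical and automorphic embeddings}\label{appl}

The nef line bundle $P$ lets us trade copies of $K_X$ for copies of $L$.

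\begin{corollary}\label{canonical}
Let $X$ be a smooth projective $n$-fold with large fundamental group and $L$ an ample line bundle.
\begin{enumerate}
\item If $\tau L-K_X$ is nef, then $K_X+mL$ is very ample for every integer $m\ge2n+2+\tau$.
\item If $K_X\equiv pL$ with $p>0$, then $mK_X$ is $k$-jet ample for $k\ge1$ and every integer $m\ge(k+1)\big(1+\frac{n+1}p\big)$.
\item If $K_X$ is ample, then $mK_X$ is very ample for $m\ge2n+4$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $k=1$ and $P=(m-2n-2)L-K_X$ in Theorem~\ref{main}. For (2), take $P=(m-k-1)K_X-(k+1)(n+1)L$. Part (3) is the case $L=K_X$, $k=1$ of (2).
\end{proof}

For example, let $X$ be the quotient of the unit ball by a torsion-free cocompact lattice in $SU(n,1)$. The tautological line bundle descends to an ample line bundle $L$ with $K_X=(n+1)L$. So $(2k+2)K_X$ is $k$-jet ample for all $k\ge1$, whatever the dimension and the injectivity radius.

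For non-compact quotients we use case (B), taking for $V$ the compactification of Baily and Borel \cite{BB}.

\begin{corollary}\label{modular}
Let $X=\Gamma\backslash\Omega$ be the quotient of a bounded symmetric domain of dimension $n$ by a neat arithmetic group. Let $L$ be an ample line bundle on its Baily--Borel compactification, and suppose that $K_X\cong pL|_X$ for an integer $p$. Then the algebraic sections of $wL$ on $X$ separate points and tangent vectors for every $w\ge2(p+n+1)$.

In particular, for $g\ge2$ and any neat arithmetic subgroup $\Gamma\subset Sp(2g,\QQ)$, the Siegel modular forms of any one weight $w\ge g^2+3g+4$ separate points and tangent vectors on $\Gamma\backslash\mathfrak H_g$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $Y=\Omega$, $k=1$ and $P=(w-2(p+n+1))L$. In the Siegel case, $L$ is the Hodge line bundle, $p=g+1$ and $n=g(g+1)/2$. By Koecher's principle, the sections of $wL$ on $X$ are the modular forms of weight $w$.
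\end{proof}

\end{document}
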